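\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\rk}{{\sf rk}}
\newcommand{\Tor}{{\sf Tor}}
\newcommand{\Ext}{{\sf Ext}}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{The homological localization of a wedge of circles is aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a subring of $\QQ$. We prove that Bousfield's $HR$-localization of a free group has no homology above degree one, so that the $HR$-localization of a wedge of circles is aspherical. It follows that the $HR$-localization of any connected space is obtained by localizing its Kan loop group degreewise. The main algebraic result is that a transfinitely nilpotent group with torsion-free $H_1$ and trivial $H_2$ is locally virtually free-by-cyclic and has trivial higher homology. We also show that the $HR$-length of a non-cyclic free group is at least $\omega^\omega$.
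\end{abstract}
\maketitle

\section*{\bf Introduction}

Let $R$ be a subring of $\QQ$. Bousfield \cite{B75,B77} constructed a localization of spaces $X\to X_{HR}$, which inverts $R$-homology equivalences, and a localization of groups $G\to LG$ such that $\pi_1(X_{HR})=L\pi_1X$. Both are well understood on nilpotent objects. The first non-nilpotent case is a wedge of circles, whose fundamental group $F$ is free. The group $LF$ is uncountable, and it is described either by a transfinite tower or by infinite systems of equations \cite{FOS}. By construction $H_2(LF;R)=0$. Does the higher homology vanish too? Equivalently, is the localization of a wedge of circles a $K(\pi,1)$? To our knowledge this basic question about Bousfield's construction has been open for every $R$.

The question also underlies the theory of right exact localizations. Akhtiamov, Ivanov and Pavutnitskiy \cite{AIP} proved that $L$ agrees with its zero derived functor. The higher derived functors ${\sf L}_nL$ are built from the groups $LF$, so their meaning depends on the answer. We show that the answer is positive.

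\medskip
\noindent{\bf Theorem \ref{th_aspherical}.} {\it Let $X$ be a connected space such that $H_1(X;R)$ is torsion-free and $H_n(X;R)=0$ for $n\geq2$, for example any wedge of circles. Then $X_{HR}\simeq K(L\pi_1X,1)$. In particular, $H_n(LF;\ZZ)=0$ for every free group $F$ and all $n\geq2$.}
\medskip

Together with right exactness, this reduces the localization of spaces to the localization of groups. Let $\mathcal G$ be the Kan loop group functor and $\overline W$ the classifying space functor.

\medskip
\noindent{\bf Theorem \ref{th_derived}.} {\it For every connected space $X$ we have $X_{HR}\simeq\overline W(L\mathcal GX)$, where $L$ is applied degreewise. In particular, ${\sf L}_nL(G)\cong\pi_{n+1}(K(G,1)_{HR})$ for every group $G$ and all $n\geq0$.}
\medskip

Degreewise constructions of this kind were used for completions by Bousfield and Kan \cite{BK}, and for localization at a set of primes by Bastardas and Casacuberta \cite{BC}. Both theorems rest on the following result, which makes no finiteness assumption.

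\medskip
\noindent{\bf Theorem \ref{th_main}.} {\it Let $E$ be a transfinitely $R$-nilpotent group such that $H_1(E;R)$ is torsion-free and $H_2(E;R)=0$. Then every finitely generated subgroup of $E$ is virtually free-by-cyclic, and $H_n(E;\ZZ)=0$ for all $n\geq2$.}
\medskip

The $HR$-length of a group $G$ is the length of the transfinite lower $R$-central series of $LG$. For non-cyclic free groups, Ivanov and Mikhailov proved the lower bounds $\omega+2$ for $R=\ZZ$ \cite{IM18} and $\omega+1$ for $R=\QQ$ \cite{IM19}.

\medskip
\noindent{\bf Theorem \ref{th_length}.} {\it The $HR$-length of a non-cyclic free group is at least $\omega^\omega$.}
\medskip

Section \ref{s_unfibred} collects the facts about finitely generated groups that we need. Its arguments build on Kielak's theorem on Novikov rings \cite{Ki} and on Fisher's use of the two opposite Novikov rings to lower the dimension of a kernel \cite{Fi}. The closest earlier work we know is the study of coherent RFRS groups by Fisher, Linton and S\'anchez-Peralta \cite{FLS}.

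The main difficulty is that $LF$ is not residually nilpotent, so nilpotent quotients do not see all of it. We use hypercentral modules instead (Section \ref{s_hyper}). Every finitely generated subgroup acts on such a module locally unipotently, but the whole group can act in a truly transfinite way. In Section \ref{s_main} we filter a countable group by derivations into the duals of these modules, in the spirit of the torsion-free derived series of Cochran and Harvey \cite{CH}. We then show that the last quotient has no higher homology. Sections \ref{s_spaces} and \ref{s_length} contain the applications. We do not treat $R=\ZZ/p$, and we do not determine the exact $HR$-length.

\section{\bf Preliminaries}

Unless otherwise stated, a $G$-module is a left $\QQ G$-module and $I_G\subset\QQ G$ is the augmentation ideal. We write $\otimes_G$ for $\otimes_{\QQ G}$, and $Y^*$ for the full linear dual of a module $Y$. A derivation is a map $d$ with $d(gh)=d(g)+gd(h)$. The free kernel of a free-by-cyclic group may have infinite rank.

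\subsection{$HR$-localization}
A homomorphism is an {\it $HR$-map} if it is bijective on $H_1(-;R)$ and surjective on $H_2(-;R)$. The functor $L=L_R$ is the localization with respect to these maps. Put $\gamma_1^RG=G$, let $\gamma_{\alpha+1}^RG$ be the kernel of $\gamma_\alpha^RG\to R\otimes(\gamma_\alpha^RG/[\gamma_\alpha^RG,G])$, and take intersections at limit ordinals. We write $\gamma_\alpha=\gamma_\alpha^\ZZ$. A group is {\it transfinitely $R$-nilpotent} if this series reaches $1$. We use the following results.
\begin{enumerate}
\item[(B1)] The map $G\to LG$ is an $HR$-map. Local groups are transfinitely $R$-nilpotent and closed under limits. If $F$ is free of finite rank, then the completion $\hat F_R=\varprojlim(F/\gamma_nF)\otimes R$ is local, and $LF\to\hat F_R$ is surjective with kernel $\gamma_\omega^RLF$ \cite{B77}.
\item[(B2)] A connected space is $HR$-local if and only if all its homotopy groups are $HR$-local groups and $\pi_n$ is an $H\ZZ$-local $\ZZ[\pi_1]$-module for $n\geq2$ \cite[Th.~5.5]{B75}. Here a module is $H\ZZ$-local if it is local with respect to the module maps that are bijective on $H_0(\pi_1;-)$ and surjective on $H_1(\pi_1;-)$.
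\item[(B3)] If all components of a simplicial group are $HR$-local, then so is its $\pi_0$. This is right exactness \cite[\S\S2.3, 4.2]{AIP}.
\end{enumerate}

\subsection{Division rings and ranks}
A finitely generated group is RFRS if and only if it is residually (virtually abelian and locally indicable) \cite[Th.~6.3]{OS}. This description is all we use. Such groups are torsion-free.

Let $\Gamma$ be a group whose finitely generated subgroups are residually (amenable and locally indicable). Then $\QQ\Gamma$ embeds in its Linnell division ring $\DD_\Gamma$. We write $\rk_\Gamma A$ for the rank of a matrix $A$ over $\DD_\Gamma$. Matrices have finitely many columns, but may have infinitely many rows.
\begin{enumerate}
\item[(D1)] We have $\DD_H\subseteq\DD_\Gamma$ for $H\leq\Gamma$, and $\DD_\Gamma=\DD_H\otimes_H\QQ\Gamma$ if the index is finite. If $H=K\rtimes\langle t\rangle$ with $t$ of infinite order, then $\DD_H$ is the Ore division ring of the twisted Laurent polynomial ring $\DD_K[t^{\pm1}]=\DD_K\otimes_K\QQ H$. If $\Gamma$ is amenable, then $\DD_\Gamma$ is the Ore division ring of $\QQ\Gamma$. See \cite[\S3]{OS}.
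\item[(D2)] Let $\Gamma$ be finitely generated, and let $\Gamma/K_i$ be quotients of the same kind, where the $K_i$ form a downward directed family with trivial intersection. For every matrix $A$ over $\QQ\Gamma$ we have $\rk_{\Gamma/K_i}A=\rk_\Gamma A$ for all sufficiently small $K_i$. This follows from the approximation and universality theorems \cite[Th.~1.2, Cor.~1.3]{JZ}.
\item[(D3)] Let $\Gamma\neq1$ be finitely generated and RFRS, and let $J$ be an $r\times m$ matrix over $\QQ\Gamma$ of rank $r$. Then there is a finite index subgroup $H=K\rtimes\langle t\rangle$ such that $J$, rewritten as a matrix over $\QQ H$, has a right inverse over each of the Novikov rings $\QQ K((t))$ and $\QQ K((t^{-1}))$. This is \cite[Th.~5.2]{Ki} for a complex with two terms; see also \cite[Prop.~3.2]{Fi}.
\item[(D4)] If $K$ is free, then submodules of free $\QQ K$-modules are free, and $\DD_K$ is a universal localization of $\QQ K$ \cite{Co,Le}. Hence $\Tor_1^{\QQ K}(\DD_K,\DD_K)=0$ \cite[Ch.~4]{Sc}.
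\end{enumerate}

\subsection{Trees}
We use the Almost Stability Theorem \cite[III.8.5]{DD} in the following form.
\begin{enumerate}
\item[(T)] Let $K$ be torsion-free and let $d:K\to M$ be a derivation into a free $\QQ K$-module. Then $M$, with the affine action $g\cdot u=gu+d(g)$, is the vertex set of a $K$-tree with trivial edge stabilizers.
\end{enumerate}
Indeed, $M$ consists of the finitely supported functions on a free $K$-set. We have $d(g)=g\xi-\xi$ for some function $\xi$ on this set, and $\xi+M$ is a $K$-stable almost equality class.

\section{\bf Unfibred groups}\label{s_unfibred}

\begin{Definition}
A group is {\it unfibred} if it is finitely generated, RFRS, and has no subgroup $A\rtimes\ZZ$ with $A$ non-trivial and finitely generated.
\end{Definition}

\subsection{Free kernels}

\begin{Lemma}\label{l_window}
Let $\Gamma\neq1$ be finitely generated and RFRS. Suppose we are given finitely many pairs $Z\subseteq C$, where $C$ is a free $\QQ\Gamma$-module with a finite basis and $Z$ is any submodule. Then there is a finite index subgroup $H=K\rtimes\langle t\rangle$ such that for each pair there is a $\QQ K$-linear map $\theta:C\to C$ with
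$$(1-\theta)C\subseteq Z,\qquad\theta Z\subseteq W.$$
Here $W$ is the span of finitely many $K$-orbits of $\Gamma$-translates of basis elements.
\end{Lemma}
\begin{proof}
It suffices to treat the direct sum of the pairs and take the diagonal components of $\theta$. Let $J$ be a matrix whose rows lie in $Z$ and form a basis of the $\DD_\Gamma$-span of $Z$. Apply (D3), regard everything over $\QQ H$, and let $P_\pm$ be the two right inverses of $J$.

By (D1), each $z\in Z$ equals $vJ$ for a row $v$ over $\DD_H$. The division ring $\DD_K((t^{\pm1}))$ contains $\DD_H$ and the corresponding Novikov ring. In it we get $zP_\pm=v$. Thus $z=zP_+J=zP_-J$.

Grade rows by the exponent of $t$, denote truncations by square brackets, and put
$$\sigma(c)=[cP_+]_{<0}+[cP_-]_{\geq0},\qquad\theta(c)=c-\sigma(c)J.$$
The row $\sigma(c)$ has finite support, and $\sigma$ is $\QQ K$-linear. For $z\in Z$ we have
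$$\theta(z)=(zP_+-\sigma(z))J=(zP_--\sigma(z))J.$$
The row $zP_+-\sigma(z)$ lies in degrees $\geq0$, and $zP_--\sigma(z)$ lies in degrees $<0$. If the entries of $J$ have degrees in $[-\ell,\ell]$, then so has $\theta(z)$. Take $W$ to be the part of $C$ in these degrees.
\end{proof}

\begin{Proposition}\label{p_free}
Suppose in Lemma \ref{l_window} that $\Gamma$ is unfibred and that one of the pairs consists of the cycles and the $1$-chains of a Cayley graph of $\Gamma$. Then $K$ is free. In particular, unfibred groups are virtually free-by-cyclic and have cohomological dimension at most two.
\end{Proposition}
\begin{proof}
Use that pair. Let $\Xi$ be the subgraph consisting of all vertices and of the edges spanning $W$. For $g\in K$ choose an edge path $c_g$ from $1$ to $g$. Since $\theta Z\subseteq W$, the formula $d(g)=\theta(c_g)+W$ defines a derivation from $K$ to the free $\QQ K$-module $C/W$. The boundary map induces $\partial:C/W\to\QQ[\pi_0\Xi]$, and $\partial d(g)=(g-1)[1]$.

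Consider the tree given by (T). The stabilizer of a vertex $u$ fixes $\partial u+[1]$. This element is non-zero, because its coefficients sum to $1$. So a finite index subgroup of the stabilizer preserves a component of $\Xi$.

The graph $\Xi$ has finitely many $K$-orbits of edges. Hence the non-trivial stabilizers of its components are conjugates of finitely many finitely generated groups $S_j$. By Grushko's theorem, each $S_j$ has only finitely many orbits of vertices of the tree with non-trivial stabilizer, and these stabilizers are finitely generated. The same therefore holds for $K$. Consequently
$$K=A_1*\dots*A_s*F,$$
where $F$ is free and the $A_i$ are finitely generated, non-cyclic and freely indecomposable.

By the Kurosh theorem, $t$ permutes the conjugacy classes of the $A_i$. If $s>0$, some element of $H\setminus K$ normalizes $A_1$, which gives a subgroup $A_1\rtimes\ZZ$. So $s=0$. The bound on the dimension follows from Serre's theorem, since $\Gamma$ is torsion-free.
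\end{proof}

\begin{Lemma}\label{l_height}
Let $H=K\rtimes\langle t\rangle$ be unfibred with $K$ free, and let $A$ be a finitely generated free factor of $K$. Then $K$ acts freely on $\Omega_n=\prod_{i=0}^nK/t^iAt^{-i}$ for some $n$.
\end{Lemma}
\begin{proof}
For a $K$-set, let $\kappa$ be the sum of the numbers $2\,{\rm rank}(S)-1$ over the orbits with non-trivial stabilizer $S$. Multiply the set by $K/A'$, where $A'$ is a free factor. By the Kurosh theorem, each $S$ is replaced by groups $S_1,\dots,S_s$ such that $S_1*\dots*S_s$ is a free factor of $S$. So $\kappa$ does not increase. If $\kappa$ is finite and unchanged, then the set of conjugacy classes of non-trivial stabilizers is unchanged.

Choose $n$ with $\kappa(\Omega_{n+1})=\kappa(\Omega_n)$. The set $\Omega_{n+1}$ arises in this way both from $\Omega_n$ and from its conjugate by $t$. Hence $t$ permutes the finitely many conjugacy classes of non-trivial stabilizers of $\Omega_n$. Since $H$ is unfibred, there are none.
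\end{proof}

\subsection{Modules}
Call a $\Gamma$-module {\it tame} if it has the form $C/Z$, where $C$ is finitely generated free, $Z$ is finitely generated projective, and $\DD_\Gamma\otimes_\Gamma Z\to\DD_\Gamma\otimes_\Gamma C$ is injective.

\begin{Proposition}\label{p_tame}
Let $\Gamma$ be unfibred and let $B$ be a finitely generated $\Gamma$-module. Then $B$ is tame in each of the following cases.
\begin{enumerate}
\item $B$ embeds in a $\DD_\Gamma$-module.
\item $B$ is finitely presented and $\Tor_1^{\QQ\Gamma}(\DD_\Gamma,B)=0$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We may assume $\Gamma\neq1$. Write $B=C/Z$ with $C$ finitely generated free. Apply Lemma \ref{l_window} to this pair and to the Cayley graph, so that $K$ is free. Put $M=\Tor_1^{\QQ K}(\DD_K,B)$. By (D1), $M$ is a module over $\DD_K[t^{\pm1}]$ whose Ore localization is $\Tor_1^{\QQ\Gamma}(\DD_\Gamma,B)$.

In case (1), (D4) gives $M=0$. In case (2), $M$ is a torsion submodule of the finitely generated $\DD_K[t^{\pm1}]$-module $\DD_K\otimes_KZ$. As this ring is a principal ideal domain, $M$ is finite-dimensional over $\DD_K$. So in both cases $\dim M<\infty$ and $\Tor_1^{\QQ\Gamma}(\DD_\Gamma,B)=0$.

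The map $\theta$ induces a $\QQ K$-linear map $B\to C/W$. Its image is free, and its kernel $B_0$ lies in the image of $W$ in $B$. Thus $B$ is the direct sum of $B_0$ and a free $\QQ K$-module, and $B_0$ is a summand of a finitely generated module. The module of relations of $B_0$ is free, and it has finite rank because $\dim M<\infty$. So $B_0$ is finitely presented. It follows that the $K$-module $B$ is induced from a finitely generated free factor $A$ of $K$.

Hence the augmentation $\QQ[K/A]\otimes B\to B$ has a $K$-equivariant section. Since $B$ is an $H$-module, the same is true for each $t^iAt^{-i}$. Composing these sections, we see that $B$ is a summand of $\QQ[\Omega_n]\otimes B$. By Lemma \ref{l_height}, $B$ is projective over $\QQ K$. The exact sequence
$$0\to\QQ[H/K]\otimes B\to\QQ[H/K]\otimes B\to B\to0$$
now shows that $Z$ is projective over $\QQ H$. By averaging, it is projective over $\QQ\Gamma$.

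Finally, $\DD_\Gamma\otimes_\Gamma Z$ embeds in $\DD_\Gamma\otimes_\Gamma C$, so it is finite-dimensional. If we write $Z$ as a summand of a free module, it therefore involves only finitely many coordinates. So $Z$ is finitely generated.
\end{proof}

\begin{Proposition}\label{p_filtration}
Let $T$ be countable and locally unfibred. Then $I_T$ is the union of a chain of left ideals $0=I_0\subseteq I_1\subseteq\dots$ such that each $I_{n+1}/I_n$ is induced from a tame module over a finitely generated subgroup.
\end{Proposition}
\begin{proof}
Call a finitely generated left ideal $I\subseteq I_T$ {\it independent} if $\DD_T\otimes_TI\to\DD_T\otimes_TI_T$ is injective. We first show that every finite set $\Phi\subset I_T$ lies in an independent ideal.

Choose a finitely generated subgroup $\Gamma$ with $\Phi\subset I_\Gamma$ for which the span $\Sigma$ of $\Phi$ in $\DD_\Gamma\otimes_\Gamma I_\Gamma$ has the least possible dimension. Then $\DD_T\otimes_{\DD_\Gamma}\Sigma$ embeds in $\DD_T\otimes_TI_T$. Let $J\subseteq I_\Gamma$ be the preimage of $\Sigma$. The module $I_\Gamma/J$ is tame by Proposition \ref{p_tame}(1). Hence $J$ is finitely generated and $\DD_\Gamma\otimes_\Gamma J\cong\Sigma$. So $\QQ T\cdot J$ is independent.

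Now exhaust $I_T$ by a chain of independent ideals $I_n$. The pair $I_n\subseteq I_{n+1}$ is induced from a pair $J\subseteq J'$ of finitely generated left ideals of $\QQ\Gamma$, for some finitely generated $\Gamma$. The ideal $J'$ is tame, and $\DD_\Gamma\otimes_\Gamma J\to\DD_\Gamma\otimes_\Gamma J'$ is injective. So Proposition \ref{p_tame}(2) applies to $J'/J$.
\end{proof}

\section{\bf Hypercentral modules}\label{s_hyper}

A $T$-module is {\it hypercentral} if it has a continuous well-ordered ascending series of submodules with trivial action on the factors. The class of such modules is closed under submodules, quotients, extensions, direct sums and tensor products. By transfinite induction, if $\Gamma\leq T$ is finitely generated, then a hypercentral module is the union of its finite-dimensional $\Gamma$-submodules.

\begin{Definition}\label{d_regular}
A hypercentral $T$-module $P$ is {\it regular} if it is faithful and the following holds for every finitely generated $\Gamma\leq T$. The module $P$ is a directed union of $\Gamma$-submodules $P_i$ such that the image $N_i$ of $\Gamma$ in ${\sf Aut}(P_i)$ is torsion-free nilpotent and every non-zero element of $\QQ N_i$ acts surjectively on $P_i$.
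\end{Definition}

The last condition says that $P_i^*$ is a torsion-free module over the Ore domain $\QQ N_i$. Note that $P^*=\varprojlim P_i^*$ and that (D2) applies to the quotients $N_i$.

\begin{Lemma}\label{l_regular}
If $T$ has a faithful hypercentral module, then every hypercentral $T$-module $Y$ embeds in a regular one.
\end{Lemma}
\begin{proof}
We may assume that $Y$ is faithful. Choose a series $(Y_\alpha)$ in which $Y_{\alpha+1}/Y_\alpha$ is spanned by one invariant vector $y_\alpha$. Consider the commutative algebra
$$\mathcal O=\bigotimes_\alpha\ {\sf Sym}(Y/Y_\alpha)/(y_\alpha-1).$$
It is hypercentral as a module. Put $P=Y\otimes\mathcal O\supseteq Y\otimes1$.

Let $V\subseteq Y$ be a finite-dimensional $\Gamma$-submodule. The spaces $V_\alpha=V\cap Y_\alpha$ form a complete flag, and $\Gamma$ acts through the unitriangular group $UT(V)$ of this flag. Let $\mathcal O_V\subseteq\mathcal O$ be the tensor product of the algebras ${\sf Sym}(V/V_\alpha)/(y_\alpha-1)$ over the indices $\alpha$ at which the flag jumps. It is the ring of polynomial functions on the space of tuples $(\xi_\alpha)$, where $\xi_\alpha\in(V/V_\alpha)^*$ and $\xi_\alpha(y_\alpha)=1$. The group $UT(V)$ acts simply transitively on this space. The submodules $P_V=V\otimes\mathcal O_V$ form a directed family with union $P$.

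Let $N$ be the image of $\Gamma$ in $UT(V)$ and let $U$ be its Zariski closure. Then $U(\QQ)$ is the Malcev completion of $N$. As a $U$-variety, $UT(V)$ is the product of $U$ with an affine space on which $U$ acts trivially. Hence $\mathcal O_V$, and therefore $P_V$, is a direct sum of copies of the coordinate ring of $U$. The dual of this coordinate ring is the completion of $\QQ N$ at its augmentation ideal. By the theorems of Jennings and Quillen, this completion contains $\QQ N$ and its associated graded ring is an enveloping algebra \cite{Qu}. So it has no zero divisors, and $P_V^*$ is torsion-free.
\end{proof}

\begin{Proposition}\label{p_vanishing}
If $T$ is countable and locally unfibred and $P$ is regular, then $H^2(T;P)=0$.
\end{Proposition}
\begin{proof}
We have $H^2(T;P)=\Ext^1_{\QQ T}(I_T,P)$. It suffices to show that $\Ext^1_{\QQ\Gamma}(C/Z,P)=0$ for every tame module $C/Z$ over a finitely generated $\Gamma\leq T$. Indeed, an extension of $I_T$ by $P$ can then be split step by step along the chain of Proposition \ref{p_filtration}.

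Write $Z=(\QQ\Gamma)^ne$ with $e$ an idempotent matrix. The inclusion $Z\to C$ is given by a matrix $A=eA$ with $\rk_\Gamma A=\rk_\Gamma e$. A homomorphism $Z\to P$ is a column $y=ey$ with entries in $P$, and we must solve $Ax=y$.

Take $i$ so large that $y\in P_i^n$ and $\rk_{N_i}A=\rk_{N_i}e$. Then $A$ and $e$ have the same column space over $\DD_{N_i}$. Clearing denominators gives $AX=eq$ for a matrix $X$ over $\QQ N_i$ and some $0\neq q\in\QQ N_i$. Write $y=qy'$ with $y'\in P_i^n$. Then $AXy'=ey=y$.
\end{proof}

Let $\Gamma'$ be a group with generators $s_1,\dots,s_m$. Let $A$ be the matrix of Fox derivatives of all its relations, and let $u_g$ be the row of Fox derivatives of a word representing $g\in\Gamma'$. Derivations $d:\Gamma'\to M$ correspond to columns $x\in M^m$ with $Ax=0$, and $d(g)=u_gx$.

\begin{Lemma}\label{l_detect}
Let $\Gamma'\to\Gamma$ be an epimorphism onto an RFRS group, let $g$ lie in its kernel, and let $P$ be a regular $\Gamma$-module. Suppose that $d(g)\neq0$ for some derivation $d:\Gamma'\to P^*$. Then
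$$\rk_\Gamma\binom{A}{u_g}>\rk_\Gamma A,$$
and $g$ survives in a virtually abelian, locally indicable quotient of $\Gamma'$.
\end{Lemma}
\begin{proof}
For large $i$ the image of $d(g)$ in $P_i^*\subseteq\DD_{N_i}\otimes_{N_i}P_i^*$ is non-zero. So $u_g$ is not in the row space of $A$ over $\DD_{N_i}$. By (D2), the inequality holds over $\Gamma$. By (D2) again, it holds over some virtually abelian, locally indicable quotient $Q$ of $\Gamma$.

Thus there is a column $x$ over $\DD_Q$ with $Ax=0$ and $u_gx\neq0$. After clearing denominators, $x$ has entries in $\ZZ Q$. Choose a finite quotient $\bar Q$ of $Q$ such that $u_gx\neq0$ in $\ZZ\bar Q$. We obtain a homomorphism $\Gamma'\to\ZZ\bar Q\rtimes Q$ which does not kill $g$. Its target is virtually abelian and locally indicable.
\end{proof}

\section{\bf Groups with trivial second homology}\label{s_main}

\subsection{Countable groups}

\begin{Proposition}\label{p_countable}
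Let $G$ be a countable group with $H_2(G;\QQ)=0$. Then $G$ has a locally unfibred quotient $T$ such that $H_1(G;\QQ)\cong H_1(T;\QQ)$ and $H_n(T;\ZZ)=0$ for $n\geq2$.
\end{Proposition}
\begin{proof}
Homology commutes with ascending unions. So $H_2(G;Y)=0$, and hence $H^2(G;Y^*)=0$, for every hypercentral $G$-module $Y$. This gives the following lifting property.
\begin{enumerate}
\item[$(*)$] If $Y\subseteq Y'$ are hypercentral $G$-modules, then every derivation $G\to Y^*$ lifts to a derivation $G\to(Y')^*$.
\end{enumerate}
For a derivation $d:G\to Y^*$, let $Y^+=\QQ\oplus Y$ be the module with action
$$g^{-1}(\mu,y)=(\mu+d(g)(y),\,g^{-1}y).$$
It is an extension of $Y$ by the trivial submodule $\QQ$, so it is hypercentral.

\smallskip
{\it Step 1. Construction of $T$.}
We define a descending series of normal subgroups $G_\alpha$, starting from $G_0=G$, such that each $T_\alpha=G/G_\alpha$ has a faithful hypercentral module. Suppose that there are a regular $T_\alpha$-module $P_\alpha$ and a derivation $d_\alpha:G\to P_\alpha^*$ which does not vanish on $G_\alpha$. Choose one such pair and put
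$$G_{\alpha+1}=\{g\in G_\alpha\mid d_\alpha(g)=0\}.$$
This is the kernel of the action of $G$ on $P_\alpha^+$. At limit ordinals take the intersection of the subgroups and the direct sum of the faithful modules.

The series descends strictly, so the process stops. Let $T$ be the last quotient. Lemma \ref{l_regular} and $(*)$ give the following.
\begin{enumerate}
\item[$(**)$] For every hypercentral $T$-module $Y$, every derivation $G\to Y^*$ factors through $T$.
\end{enumerate}
Taking $Y=\QQ$, we get $H_1(G;\QQ)\cong H_1(T;\QQ)$. By transfinite induction, every finitely generated subgroup of every $T_\alpha$ is RFRS. The successor step is Lemma \ref{l_detect}, and the limit step holds because the property is residual.

\smallskip
{\it Step 2. Commuting elements.}
Let $Y$ be a hypercentral $T$-module and $d:T\to Y^*$ a derivation. Let $a,b\in T$ commute and act trivially on $Y$. We claim that $d(a)$ and $d(b)$ are linearly dependent.

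The module $Y^+\otimes Y$ contains $\QQ\otimes Y=Y$. By $(*)$ and $(**)$, $d$ lifts to a derivation $d':T\to(Y^+\otimes Y)^*$. From $ab=ba$ we get $(a-1)d'(b)=(b-1)d'(a)$. Evaluating both sides on $(0,y)\otimes y'$ gives
$$d(a)(y)\,d(b)(y')=d(b)(y)\,d(a)(y')$$
for all $y,y'\in Y$. This proves the claim.

\smallskip
{\it Step 3. The group $T$ is locally unfibred.}
Suppose that $\Gamma=\Delta\rtimes\ZZ\leq T$, where $\Delta\neq1$ is finitely generated. Let $\Gamma_\beta$ be the image of $\Gamma$ in $T_\beta$, and let $\alpha>0$ be the least ordinal for which $\Gamma\to\Gamma_\alpha$ is injective.

Assume first that $\alpha$ is a limit ordinal. By (D1), $H_1(\Gamma;\DD_\Gamma)$ is the Ore localization of $H_1(\Delta;\DD_\Delta)$. The latter is finite-dimensional over $\DD_\Delta$, so $H_1(\Gamma;\DD_\Gamma)=0$. Thus the Fox matrix $A$ of $\Gamma$ on generators $s_1,\dots,s_m$ has rank $m-1$. By (D2) there is $\beta_0<\alpha$ such that $\Gamma_\beta\neq1$ and $\rk_{\Gamma_\beta}A=m-1$ for all $\beta\geq\beta_0$.

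Take $1\neq g\in\Gamma$ which is trivial in $T_{\beta_0}$. For some $\beta\geq\beta_0$ it is trivial in $T_\beta$ and satisfies $d_\beta(g)\neq0$. By Lemma \ref{l_detect}, the matrix $\binom{A}{u_g}$ has rank $m$ over $\Gamma_\beta$. This is impossible, since it annihilates the non-zero column $(s_j-1)_j$.

Now assume that $\alpha=\beta+1$. The derivation $d_\beta$ embeds the non-trivial kernel $D$ of $\Gamma\to\Gamma_\beta$ equivariantly in $P_\beta^*$. In particular, $D$ is abelian. If $D=\Gamma$, then $D$ contains $\ZZ^2$. Otherwise take $1\neq a\in D$ and $h\in\Gamma\setminus D$, and put $b=hah^{-1}$. Then $d_\beta(a)$ and $d_\beta(b)=hd_\beta(a)$ are linearly independent, because the modules $P_i^*$ of Definition \ref{d_regular} are torsion-free. In both cases $D$ contains two elements with linearly independent values of $d_\beta$. This contradicts Step 2.

\smallskip
{\it Step 4. The homology of $T$.}
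Let $c\in H^2(T;\QQ)$. Embed the trivial module $\QQ$ in a regular module $P$ and put $Y=P/\QQ$. Write the action on $P=\QQ\oplus Y$ as $g(\mu,y)=(\mu+b_g(y),gy)$. By Step 3 and Proposition \ref{p_vanishing}, $c$ vanishes in $H^2(T;P)$. So $c$ is represented by the cocycle $(g,h)\mapsto b_g(e(h))$ for some derivation $e:T\to Y$.

Since $H^2(G;\QQ)=0$, there is a function $f:G\to\QQ$ with
$$f(gh)=f(g)+f(h)+b_g(e(h)).$$
Let $Y'=Y\oplus\QQ$ be the hypercentral $T$-module with action $g(y,\lambda)=(gy+\lambda e(g),\lambda)$. The displayed identity, together with $b_{gh}(y)=b_h(y)+b_g(hy)$, shows that
$$d(g)(y,\lambda)=b_{g^{-1}}(y)+\lambda f(g^{-1})$$
defines a derivation $d:G\to(Y')^*$. By $(**)$, $f$ factors through $T$. Hence $c=0$, and so $H_2(T;\QQ)=0$.

By Proposition \ref{p_free}, $T$ has homological dimension at most two. So $H_n(T;\ZZ)=0$ for $n\geq3$, and $H_2(T;\ZZ)$ is torsion-free. Therefore $H_2(T;\ZZ)=0$ as well.
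\end{proof}

\subsection{Transfinitely nilpotent groups}

\begin{Theorem}\label{th_main}
Let $E$ be a transfinitely $R$-nilpotent group such that $H_1(E;R)$ is torsion-free and $H_2(E;R)=0$. Then $E$ is locally unfibred, hence locally virtually free-by-cyclic, and $H_n(E;\ZZ)=0$ for all $n\geq2$.
\end{Theorem}
\begin{proof}
Homology commutes with directed unions. So every countable subgroup of $E$ lies in a countable subgroup in which its second homology, and the kernel of its first homology in $H_1(E;R)$, are killed. Repeating this countably many times, we see that $E$ is the directed union of the countable subgroups $G$ with $H_2(G;R)=0$ and $H_1(G;R)\subseteq H_1(E;R)$.

For such a $G$, let $T=G/K$ be given by Proposition \ref{p_countable}. The map $H_1(G;R)\to H_1(T;R)$ is injective, since its source is torsion-free. Also $H_2(T;R)=0$. The five-term exact sequence gives $R\otimes(K/[K,G])=0$. By transfinite induction, $K\leq\gamma_\alpha^RE$ for all $\alpha$. Thus $K=1$ and $G=T$. The theorem follows by passing to the union.
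\end{proof}

\section{\bf Localizations of spaces and derived functors}\label{s_spaces}

\begin{Theorem}\label{th_aspherical}
Let $X$ be a connected space such that $H_1(X;R)$ is torsion-free and $H_n(X;R)=0$ for $n\geq2$. Then $X_{HR}\simeq K(L\pi_1X,1)$, and $H_n(L\pi_1X;\ZZ)=0$ for $n\geq2$.
\end{Theorem}
\begin{proof}
By Hopf's theorem $H_2(\pi_1X;R)=0$. By (B1), the group $E=L\pi_1X$ satisfies the assumptions of Theorem \ref{th_main}. Hence $X\to K(E,1)$ is an $R$-homology equivalence. Its target is local by (B2).
\end{proof}

The next lemma is an application of the description of local groups by equations \cite{FOS}. In it, modules are taken over $\ZZ\pi$, and $I\subset\ZZ\pi$ is the augmentation ideal.

\begin{Lemma}\label{l_module}
If $M$ is a $\pi$-module and $D=M\rtimes\pi$ is an $H\ZZ$-local group, then $M$ is an $H\ZZ$-local module.
\end{Lemma}
\begin{proof}
Consider a possibly infinite system $x_i=m_i+\sum_ja_{ij}x_j$, where $m_i\in M$, $a_{ij}\in I$, and each sum is finite. It can be written as a system of group equations $x_i=m_i\prod[g,x_j]^{\pm1}$ with $g\in\pi$. Adjoining a formal solution to $D$ gives an $H\ZZ$-map, so there is a unique solution in $D$. The projections of its entries to $\pi$ normally generate a subgroup $U$ with $U=[U,\pi]$. This subgroup is trivial by (B1). Thus every such system has a unique solution in $M$.

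Let $\varphi:A\to A'$ be a module map which is bijective on $H_0$ and surjective on $H_1$. Write each $x\in A'$ as $x=\varphi(a_x)+\sum_yc_{xy}y$ with $c_{xy}\in I$. Let $\tilde A$ be obtained from $A$ by adjoining a formal solution of this system. Then ${\sf Hom}(\tilde A,M)={\sf Hom}(A,M)$.

The map $\tilde A\to A'$ is surjective, bijective on $H_0$ and surjective on $H_1$. So its kernel $U$ satisfies $U=IU$. Since $D$ is transfinitely nilpotent, every homomorphism $\tilde A\to M$ kills $U$. Hence ${\sf Hom}(A',M)={\sf Hom}(A,M)$.
\end{proof}

\begin{Theorem}\label{th_derived}
For every connected space $X$, represented by a reduced simplicial set, we have $X_{HR}\simeq\overline W(L\mathcal GX)$. In particular, ${\sf L}_nL(G)\cong\pi_{n+1}(K(G,1)_{HR})$ for every group $G$ and all $n\geq0$.
\end{Theorem}
\begin{proof}
Put $A=L\mathcal GX$. The components of $\mathcal GX$ are free. By Theorem \ref{th_aspherical}, the map $\mathcal GX\to A$ induces in each simplicial degree an isomorphism on group homology with coefficients in $R$. The homology spectral sequence of a simplicial group shows that $X\simeq\overline W\mathcal GX\to\overline WA$ is an $R$-homology equivalence.

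It remains to show that $\overline WA$ is local. By (B3), $\pi_0A$ is local. For $n\geq1$, the components of the simplicial group ${\sf Map}(S^n,A)$ of unpointed maps are finite limits of components of $A$, so they are local. By (B3), the group
$$\pi_0{\sf Map}(S^n,A)=\pi_nA\rtimes\pi_0A$$
is $HR$-local, and hence $H\ZZ$-local. The group $\pi_nA$ is $HR$-local, being the kernel of a map of local groups. It is an $H\ZZ$-local module by Lemma \ref{l_module}. So (B2) applies.

For the last assertion, note that $\mathcal G(K(G,1))$ is a free simplicial resolution of $G$.
\end{proof}

\section{\bf The $HR$-length of a free group}\label{s_length}

Let $F$ be the free group on $x,y$. Let $N_R$ be the kernel of $L_RF\to\hat F_R$; it is an $HR$-local group. We first show that $N_\QQ$ is again the localization of a free group.

\begin{Proposition}\label{p_selfsimilar}
If a subset $S\subset N_\QQ$ represents a basis of $H_1(N_\QQ;\QQ)$, then $L_\QQ F(S)\to N_\QQ$ is an isomorphism.
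\end{Proposition}
\begin{proof}
It suffices to show that $H_2(N_\QQ;\QQ)=0$. Put $E=L_\QQ F$ and regard $M=\QQ[\hat F_\QQ]$ as a right $E$-module. Then $H_2(N_\QQ;\QQ)=H_2(E;M)$. We have $\bigcap_jMI_E^j=0$, because $\hat F_\QQ$ is residually torsion-free nilpotent.

The group $E$ is a directed union of countable, locally unfibred subgroups $T$ with $H_2(T;\QQ)=0$. Take the chain $I_n$ of Proposition \ref{p_filtration} for such a $T$. The module $I_T/I_n$ has flat dimension at most one. Hence
$$\Tor_1^{\QQ T}(\QQ,I_n)\subseteq\Tor_1^{\QQ T}(\QQ,I_T)=H_2(T;\QQ)=0.$$
The ideal $I_n$ has a resolution $0\to Z\to C\to I_n\to0$ by finitely generated projective modules. The map $M'\otimes_TZ\to M'\otimes_TC$ is injective for $M'=\QQ$. It is therefore injective for $M'=M/MI_E^j$, and so also for $M'=M$. Thus $\Tor_1^{\QQ T}(M,I_n)=0$. Passing to unions gives $H_2(T;M)=0$, and then $H_2(E;M)=0$.
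\end{proof}

\begin{Theorem}\label{th_length}
The $HR$-length of a non-cyclic free group is at least $\omega^\omega$.
\end{Theorem}
\begin{proof}
Every non-cyclic free group retracts onto $F$, so it suffices to treat $F$. The five-term exact sequence gives embeddings
$$H_2(\hat F_R;R)\to R\otimes(N_R/[N_R,L_RF]),$$
natural in $R$. Ivanov and Mikhailov proved that $H_2(\hat F_\ZZ;\ZZ)\to H_2(\hat F_\QQ;\QQ)$ has uncountable image \cite{IM19}. So there are $u,v\in N_\ZZ$ with linearly independent images in $H_1(N_\QQ;\QQ)$.

Put $E=L_\ZZ F$. Let $\phi:E\to N_\ZZ\leq E$ be the homomorphism with $\phi(x)=u$ and $\phi(y)=v$. It covers a homomorphism $L_\QQ F\to N_\QQ\leq L_\QQ F$, which is injective by Proposition \ref{p_selfsimilar}. Hence $\phi^n(x)$ has non-trivial image in $L_\QQ F$ for every $n$.

Put $E_0=E$ and $E_{n+1}=\gamma_\omega E_n$. Since $E_1=N_\ZZ$, we have $\phi^n(E)\leq E_n$. We claim that
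$$[E_n,\gamma_\beta E]\leq\gamma_{\beta+\omega^n}E\qquad\text{for all }\beta\geq1.$$
This is clear for $n=0$. If it holds for $n$, then the three subgroups lemma gives $[\gamma_jE_n,\gamma_\beta E]\leq\gamma_{\beta+\omega^nj}E$ for all finite $j$. Intersecting over $j$ proves it for $n+1$.

It follows that $\phi^{n+1}(x)\in[E_n,E]\leq\gamma_{\omega^n}E$. The map $E\to L_\QQ F$ factors through $L_RF$. Therefore $\gamma_{\omega^n}^RL_RF\neq1$ for every $n$.
\end{proof}

\end{document}
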